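\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\hm}{\mathcal H^{n-1}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[The S-inequality without symmetry]{The S-inequality and the modified Gaussian isoperimetric inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gaussian measure, S-inequality, isoperimetric inequality, inradius, variational method}
\subjclass[2020]{52A40, 60E15, 49Q20}

\begin{abstract}
We prove that, among all Borel sets of given Gaussian measure, $o$-symmetric strips uniquely minimize the product of the Gaussian perimeter and the inradius of the convex hull. This answers Lata{\l}a's questions (ICM 2002) whether convexity and symmetry can be removed from the modified isoperimetric inequality of Lata{\l}a and Oleszkiewicz. We deduce functional forms of that inequality and a sharp S-inequality for all convex sets.
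\end{abstract}
\maketitle

\section{Introduction}
In the Brunn--Minkowski theory, geometric measures arise by differentiating volume, and isoperimetric inequalities bound these derivatives from below. In Gaussian probability space the volume is
\[
\gamma_n(A)=\int_A\varphi_n(x)\,dx,\qquad \varphi_n(x)=(2\pi)^{-n/2}e^{-|x|^2/2}.
\]
Its differential at a convex body $K$ is the Gaussian surface area measure $S_{\gamma_n,K}$ of Huang, Xi and Zhao \cite{HXZ}. The total mass of this measure is the Gaussian perimeter $\Per(K)$, and for $K$ containing the origin in its interior
\begin{equation}\label{dil}
\frac{d}{dt}\Big|_{t=1}\gamma_n(tK)=\int_{\sn}h_K\,dS_{\gamma_n,K}=\int_K(n-|x|^2)\,d\gamma_n .
\end{equation}

Since $\gamma_n$ is not homogeneous, the behavior of $\gamma_n(tK)$ depends on the shape of $K$. Call $P=\{x:|x\cdot v|\le a\}$, with $v\in\sn$, an $o$-symmetric strip. Shepp conjectured in 1969 that, for every $o$-symmetric closed convex set $K$,
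\begin{equation}\label{S}
\gamma_n(K)=\gamma_n(P)\quad\Longrightarrow\quad\gamma_n(tK)\ge\gamma_n(tP)\quad\text{for }t\ge1 .
\end{equation}
This is the S-inequality. It was proved by Sudakov and Zalgaller \cite{SZ} for $n\le3$, by Kwapie\'n and Sawa \cite{KS} for unconditional sets, and by Lata{\l}a and Oleszkiewicz \cite{LO} in general. The last authors derived it from their \emph{modified isoperimetric inequality}: under the same hypotheses,
\begin{equation}\label{LO}
w(K)\Per(K)\ge w(P)\Per(P),
\end{equation}
where the width $w(K)$ is twice the inradius. Their proof reduces \eqref{LO} to a planar problem by Ehrhard symmetrization, and it uses both symmetry and convexity.

Versions of \eqref{S} for complex Gaussian measures and for other product measures were studied in \cite{Tk,NT1,NT2}, and related analytic inequalities in \cite{Ts}. These works all assume some symmetry of the set. Without symmetry, Landau and Shepp \cite{LS} compared dilations of convex sets of measure at least $\frac12$ with those of half-spaces. The dilation inequality of Nazarov, Sodin and Volberg \cite{NSV} (see also \cite{BN,F}) gives, for every convex $K$ and $t\geq 1$,
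\begin{equation}\label{NSV}
1-\gamma_n\Big(K+\frac{t-1}{2}(K-K)\Big)\le(1-\gamma_n(K))^{\frac{t+1}2}.
\end{equation}
It holds for all log-concave probability measures, and it does not contain \eqref{S}.

In his 2002 ICM address, Lata{\l}a \cite[Section 5]{La} raised the following problem: {\it is convexity necessary in \eqref{LO}? Can symmetry be removed, for a suitable notion of width?} He also pointed out that no functional versions of \eqref{S} and \eqref{LO} were known. To our knowledge these questions have remained open. The purpose of this paper is to answer them.

Let $B$ be the closed unit ball. For nonempty $A\subset\rn$, let
\[
r(A)=\sup\{\rho\ge0: z+\rho B\subset\conv A\text{ for some }z\in\rn\}
\]
be the inradius of its convex hull. Write $\varphi=\varphi_1$ and $\Psi(a)=\gamma_1([-a,a])$, and define $J:[0,1]\to[0,\infty)$ by
\[
J(\Psi(a))=2a\varphi(a)=\sqrt{\tfrac2\pi}\,ae^{-a^2/2},\qquad J(1)=0 .
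\]
Thus $r(P)\Per(P)=J(\gamma_n(P))$ for every $o$-symmetric strip $P$. Our main result removes convexity and symmetry at the same time.

\begin{thm}[\bf Modified isoperimetric inequality]\label{T1}
Let $A\subset\rn$ be a Borel set with $0<\gamma_n(A)<1$. Then
\begin{equation}\label{main}
r(A)\Per(A)\ge J(\gamma_n(A)).
\end{equation}
If equality holds, then $A$ differs from an $o$-symmetric strip by a null set.
\end{thm}

For $o$-symmetric $A$, the number $2r(A)$ is the least width of an $o$-symmetric strip containing $A$, which is the width proposed in \cite{La}. For general $A$ it is at most the width of any strip containing $A$, centered or not. So \eqref{LO} holds for all Borel sets with the classical minimal width as well. The convex hull cannot be omitted from the definition of $r$ when $n\ge2$, as a ball with many tiny holes shows.

Integrating \eqref{main} gives the S-inequality for arbitrary convex sets.

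\begin{thm}[\bf S-inequality without symmetry]\label{T2}
Let $K\subset\rn$ be closed and convex, and let $P$ be an $o$-symmetric strip with $\gamma_n(K)=\gamma_n(P)\in(0,1)$.
\begin{enumerate}
\item For $t\ge1$,
\[
\gamma_n\Big(K+\frac{t-1}2(K-K)\Big)\ge\gamma_n(tP).
\]
\item If $z$ is the center of a largest ball contained in $K$, then
\[
\gamma_n(z+t(K-z))\ge\gamma_n(tP)\quad\text{for }t>1,
\]
and the reverse inequality holds for $0<t<1$. Equality for one such $t$ forces $K$ to be an $o$-symmetric strip.
\item If $\int_Kx\,d\gamma_n=0$, then $\int_K|x|^2d\gamma_n\le\int_P|x|^2d\gamma_n$.
\end{enumerate}
\end{thm}

For $o$-symmetric $K$, parts (1) and (2) give \eqref{S}, and part (3) is its differential form. Part (1) is the optimal Gaussian form of \eqref{NSV}. In part (2) one cannot take an arbitrary interior point for $z$: consider $K=\{x_1\le\varepsilon\}$ and $z=0$.

Next come the functional versions. Let $\Phi$ be the standard normal distribution function and $I=\varphi\circ\Phi^{-1}$.

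\begin{thm}[\bf Functional forms]\label{T3}
Let $f:\rn\to[0,1]$ be Borel, with $\int f\,d\gamma_n>0$ and $r=r(\{f>0\})<\infty$.
\begin{enumerate}
\item If $f$ is locally Lipschitz, then
\[
J\Big(\int f\,d\gamma_n\Big)\le r\int\sqrt{I(f)^2+|\nabla f|^2}\,d\gamma_n .
\]
\item Let $s>0$, and let $g:\rn\to[0,1]$ be a Borel function such that $\Phi^{-1}(g(x+z))\ge\Phi^{-1}(f(x))+\sqrt{s^2-|z|^2}$ for all $x$ and all $|z|<s$. Then
\[
\Psi^{-1}\Big(\int g\,d\gamma_n\Big)\ge\Big(1+\frac sr\Big)\Psi^{-1}\Big(\int f\,d\gamma_n\Big).
\]
\end{enumerate}
\end{thm}

Part (1) is to \eqref{LO} what Bobkov's inequality \cite{Bo} is to Gaussian isoperimetry, and it returns \eqref{LO} when $f$ approximates an indicator. Part (2) returns \eqref{S} for $f=1_K$, $g=1_{tK}$ and $s=(t-1)r$.

A related variational problem appears in Liu's work \cite{Liu} on the $L_p$-Gaussian Minkowski problem. There one minimizes $\int h_K^p\,d\mu$ against Gaussian volume, and a lower bound on the volume prevents degeneration. The resulting Lagrange multiplier cannot be scaled away. To solve the problem without it, following \cite{HXZ}, the value $J(\frac12)$ supplied by the S-inequality is used in a barrier. This step confines that existence theorem to $o$-symmetric bodies.

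Here we put the barrier $J$ into the functional and minimize $r\Per-J(\gamma_n)$. The inradius is a functional of the same type, namely the minimum of $\int h_K\,d\mu$ over probability measures $\mu$ on $\sn$ with centroid $0$. The volume bound again prevents degeneration, and the multiplier is now determined by $J'$. We then compare a minimizer with its dilates and with its parallel sets. The first comparison bounds exactly the curvature integral that appears in the second.

The use of parallel sets of a minimizer goes back to Gromov \cite{Gr} and Bavard and Pansu \cite{BP}, with the Jacobian estimate of Heintze and Karcher \cite{HK}. Second variations of penalized Gaussian perimeters were used by Barchiesi, Brancolini and Julin \cite{BBJ}. We use neither \eqref{S} nor \eqref{LO}, so the argument also proves them anew, without symmetrization or numerical estimates.

The paper is organized as follows. Section~\ref{SecP} collects facts on the perimeter and the inradius. Inequality \eqref{main} is proved in Section~\ref{SecV}, and its equality case in Section~\ref{SecU}. Section~\ref{SecS} contains the proofs of Theorems~\ref{T2} and~\ref{T3}. It also gives sharp moment comparison for Gaussian vectors of arbitrary mean and extends Liu's barrier.

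\section{Gaussian perimeter and the inradius}\label{SecP}
We refer to Schneider \cite{Sch} for convex bodies and to Maggi \cite{M} for sets of finite perimeter. The support function of a set $K$ is $h_K(v)=\sup_{x\in K}x\cdot v$.

If $A$ has locally finite perimeter, with reduced boundary $\partial^*A$ and outer unit normal $N$, its {\it Gaussian perimeter} in a Borel set $U$ is
\[
\Per(A;U)=\int_{U\cap\partial^*A}\varphi_n\,d\hm,\qquad \Per(A)=\Per(A;\rn).
\]
Otherwise $\Per(A)=\infty$. The perimeter is at most the lower Gaussian Minkowski content $\gamma_n^+(A)$ used in \cite{La}, so \eqref{main} also holds with $\gamma_n^+$.

The perimeter is lower semicontinuous in $L^1(\gamma_n)$, and a sequence of sets with bounded perimeters has a subsequence converging in $L^1(\gamma_n)$. The Gaussian isoperimetric inequality \cite{Bor,ST} says that $\Per(A)\ge I(\gamma_n(A))$. For a $1$-Lipschitz function $d$, the coarea formula gives
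\begin{equation}\label{coarea}
\Per(\{d<t\})\le\frac{d}{dt}\gamma_n(\{d<t\})\quad\text{for almost every }t .
\end{equation}

Since $\Psi'=2\varphi$, we have for $a>0$
\begin{equation}\label{J}
J'(\Psi(a))=1-a^2,\qquad J''(\Psi(a))=-\frac{2a^2}{J(\Psi(a))}.
\end{equation}

The first lemma encloses a set, possibly unbounded, in a polyhedron with the same inradius.

\begin{lem}\label{poly}
Let $A\subset\rn$ and $0<r=r(A)<\infty$. There are distinct $v_1,\dots,v_m\in\sn$, with $m\le n+1$, and numbers $h_1,\dots,h_m$ such that the polyhedra
\[
T_t=\{x:x\cdot v_i\le h_i+t,\ i=1,\dots,m\}
\]
satisfy $A\subset T_0$ and $r(T_t)\le r+t$ whenever $T_t\ne\emptyset$. Moreover, $A$ lies in a strip of width $(n+1)r$.
\end{lem}
\begin{proof}
Let $K$ be the closed convex hull of $A$. For large $j$, the set $K_j=K\cap jB$ is a convex body. The origin lies in the convex hull of the normals at the points where a largest inscribed ball touches $\partial K_j$, since otherwise the ball could be moved and enlarged. By Carath\'eodory's theorem there are $v_i^j\in\sn$ and $c_i^j\ge0$, $1\le i\le n+1$, with
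\[
\sum_ic_i^j=1,\qquad\sum_ic_i^jv_i^j=0,\qquad\sum_ic_i^jh_{K_j}(v_i^j)=r(K_j)\le r .
\]
Pass to limits $c_i,v_i$ along a subsequence. Then $\sum c_i\,x_i\cdot v_i\le r$ for all $x_1,\dots,x_{n+1}\in K$. Discard the indices with $c_i=0$, merge equal vectors, and put $h_i=h_K(v_i)$. These numbers are finite, and
\[
\sum_ic_i=1,\qquad\sum_ic_iv_i=0,\qquad\sum_ic_ih_i\le r .
\]
Clearly $A\subset T_0$. If $z+\rho B\subset T_t$, then $z\cdot v_i+\rho\le h_i+t$ for all $i$, and averaging gives $\rho\le r+t$. Finally, some $c_i$ is at least $1/(n+1)$. For this index and $x\in A$ we have $0\le c_i(h_i-x\cdot v_i)\le\sum_kc_k(h_k-x\cdot v_k)\le r$.
\end{proof}

In particular,
\begin{equation}\label{rplus}
r(A+tB)\le r(A)+t\quad(t\ge0),\qquad\gamma_n(A)\le(n+1)r(A).
\end{equation}
To discard null sets, for $\gamma_n(A)>0$ let $\spt A$ be the support of the measure $1_A\gamma_n$, and put $r_0(A)=r(\spt A)$. Then $0<r_0(A)\le r(A)$.

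\begin{lem}\label{lsc}
If $A_j\to A$ in $L^1(\gamma_n)$ and $\gamma_n(A)>0$, then $r_0(A)\le\liminf r_0(A_j)$.
\end{lem}
\begin{proof}
Let $\rho<r_0(A)$. There is a finite set $Y\subset\spt A$ with $r(Y)\ge\rho$. Given $\varepsilon>0$, we have $Y\subset\spt A_j+\varepsilon B$ for large $j$. By \eqref{rplus}, $\rho\le r_0(A_j)+\varepsilon$.
\end{proof}

\begin{lem}\label{cut}
Let $T$ be an intersection of finitely many closed half-spaces. If $\Per(F)<\infty$ and $F\setminus T\subset RB$ up to a null set, then
\[
\Per(F\cap T)\le\Per(F)+R\,\gamma_n(F\setminus T).
\]
\end{lem}
\begin{proof}
By induction it suffices to treat $T=\{x\cdot v\le h\}$. By lower semicontinuity we may increase $h$ slightly, and so assume that $\hm(\partial^*F\cap\partial T)=0$. Let $b$ be the integral of $\varphi_n$ over the trace of $F$ on $\partial T$. The divergence theorem for the field $\varphi_nv$ on $F\setminus T$ gives
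\[
-\int_{F\setminus T}x\cdot v\,d\gamma_n\le-b+\Per(F;\rn\setminus T).
\]
Since $\Per(F\cap T)=\Per(F;T)+b$, the claim follows.
\end{proof}

\section{The variational method for the inequality}\label{SecV}
\subsection{The optimization problem}
Let $\mathcal A$ be the class of Borel sets with $\gamma_n(A)>0$, $r_0(A)<\infty$ and $\Per(A)<\infty$. By Lemma~\ref{poly} these sets have measure less than $1$. We minimize over $\mathcal A$ the functional
\[
E(A)=r_0(A)\Per(A)-J(\gamma_n(A)).
\]
Inequality \eqref{main} is trivial if $r(A)$ or $\Per(A)$ is infinite, because both are positive. It therefore suffices to show that $E\ge0$ on $\mathcal A$.

\begin{lem}\label{exist}
If $\inf_{\mathcal A}E<0$, then the infimum is attained.
\end{lem}
\begin{proof}
Let $A_j$ be a minimizing sequence with $E(A_j)\le-\varepsilon<0$. Then $J(\gamma_n(A_j))\ge\varepsilon$, so the volumes stay in a compact subset of $(0,1)$. By \eqref{rplus} and the isoperimetric inequality, $r_0(A_j)$ and $\Per(A_j)$ are bounded away from zero. Their product is at most $\max J$, so both are bounded. A subsequence converges in $L^1(\gamma_n)$. By Lemma~\ref{lsc} and lower semicontinuity of the perimeter, its limit belongs to $\mathcal A$ and minimizes $E$.
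\end{proof}

For the rest of this section, $A$ is any minimizer of $E$. We write
\[
r=r_0(A),\qquad a=\Psi^{-1}(\gamma_n(A)),\qquad J_0=J(\gamma_n(A)),\qquad\lambda=J'(\gamma_n(A))=1-a^2 .
\]
Let $T_t$ be the polyhedra of Lemma~\ref{poly} for $\spt A$, and put $T=T_0$. Subsets of $T$ have inradius at most $r$. Hence
\begin{equation}\label{obst}
r\Per(A)-J_0\le r\Per(F)-J(\gamma_n(F))\quad\text{whenever }F\subset T,\ \gamma_n(F)>0 .
\end{equation}
Let $\Sigma=\partial^*A$ and $\sigma=\varphi_n\hm|_\Sigma$, so that $|\sigma|=\Per(A)$.

\subsection{Regularity of an optimizer}
\begin{lem}\label{reg}
After a change on a null set, $A$ is open, $A\subset T$, and the following hold.
\begin{enumerate}
\item $\Sigma$ is a locally $C^{1,1}$ hypersurface, relatively open and dense in $\partial A$. The singular set $\partial A\setminus\Sigma$ is empty for $n\le7$ and has Hausdorff dimension at most $n-8$ otherwise.
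\item For $z\notin\partial A$, every point of $\partial A$ nearest to $z$ belongs to $\Sigma$.
\item The Gaussian mean curvature $H=\dv_\Sigma N-x\cdot N$ is essentially bounded on $\Sigma$, and
\begin{equation}\label{compl}
(rH-\lambda)(H+x\cdot N)=0\qquad\sigma\text{-almost everywhere}.
\end{equation}
\item For every $X\in C_c^1(\rn;\rn)$,
\begin{equation}\label{first}
\int_\Sigma(\dv_\Sigma X-x\cdot X)\,d\sigma=\int_\Sigma H\,X\cdot N\,d\sigma .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $F\triangle A$ is compactly contained in a ball $U\subset RB$ of small radius $s$. Apply \eqref{obst} to $F\cap T$, and use Lemma~\ref{cut} and the smoothness of $J$ on $(0,1)$. This gives
\begin{equation}\label{Lmin}
\Per(A)\le\Per(F)+C\gamma_n(F\triangle A),
\end{equation}
where constants may depend on $A$ and $R$. Removing a small ball from $A$ yields the bound $\hm(\Sigma\cap U)\le Cs^{n-1}$. The weight $\varphi_n$ is positive and oscillates by $O(s)$ on $U$. So the Euclidean perimeter of $A$ in $U$ exceeds that of $F$ by at most $Cs^n$.

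We use the regularity theorem for such almost minimal sets \cite{Ta}. It gives an open representative of $A$ with $\partial A=\overline\Sigma$. The set $\Sigma$ is a relatively open $C^{1,\alpha}$ hypersurface, and the singular set has the size stated in (1). At every boundary point there is a blow-up which is a perimeter minimizing cone, and the point lies in $\Sigma$ if this cone is a half-space.

A nontrivial minimizing cone contained in a half-space whose boundary passes through its vertex equals that half-space \cite[Chapter 15]{Gi}. Applied to $A$ or to its complement, this proves (2). It also shows that a point $x\in\partial A$ with $x\cdot v_i=h_i$ lies in $\Sigma$ and has $N(x)=v_i$. In particular, there is at most one such index $i$ for each $x$.

Locally, $\Sigma$ is the graph of a $C^{1,\alpha}$ function. Varying this function in \eqref{Lmin} shows that it solves the mean curvature equation weakly, with bounded right-hand side. By difference quotients and the $L^p$ estimates \cite[Chapters 8 and 9]{GT}, it lies in $W^{2,p}_{\rm loc}$ for every $p<\infty$. In the interior of $T$, variations of both signs are allowed in \eqref{obst}. There we get $rH=\lambda$, and $\Sigma$ is smooth.

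Near a point of $\Sigma\cap\partial T$, write $\Sigma$ as $\{y+(h_i-u(y))v_i\}$, with $y\in v_i^\perp$ and $u\ge0$. On $\{u>0\}$ the equation $rH=\lambda$ has the form $a^{jk}u_{jk}=f$. Here $a^{jk}$ is uniformly elliptic, and $a^{jk}$ and $f$ are smooth functions of $(y,u,\nabla u)$, hence $C^\alpha$ in $y$. On $\{u=0\}$ we have $\nabla u=0$, and $\nabla^2u=0$ almost everywhere. Thus
\[
a^{jk}u_{jk}=f1_{\{u>0\}}\quad\text{almost everywhere}.
\]
We recall the usual argument for the obstacle problem. Let $\delta(y)$ be the distance to $\{u=0\}$. Harnack's inequality on balls centered at zeros of $u$ gives $u\le C\delta^2$. The interior Schauder estimate on the ball of radius $\delta(y)/2$ about $y$ then gives $|\nabla^2u(y)|\le C$. So $u\in C^{1,1}$, which completes (1).

Almost everywhere on $\Sigma\cap\partial T$ we have $\dv_\Sigma N=0$, that is, $H=-x\cdot N=-h_i$. Elsewhere $H=\lambda/r$. This proves (3).

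If $X$ vanishes near the singular set, \eqref{first} is the divergence theorem on $\Sigma$. The singular set is $\mathcal H^{n-2}$-null. Its intersection with the support of $X$ can therefore be covered by finitely many balls, of radii $s_k$, with $\sum s_k^{n-2}$ arbitrarily small. By the area bound above, the associated cutoff functions $\eta$ make both $\int|\nabla\eta|\,d\sigma$ and $\int|1-\eta|\,d\sigma$ arbitrarily small. Applying \eqref{first} to $\eta X$ and passing to the limit proves (4).

When $n=1$, the set $\Sigma$ is discrete, $\dv_\Sigma=0$, and all the assertions are immediate.
\end{proof}

\subsection{Variational formulas}
We use two deformations of $A$ that move the polyhedron as well. The first is dilation about the origin.

\begin{lem}[\bf Dilations]\label{Ldil}
We have
\[
r\int_\Sigma(H^2-1)\,d\sigma\le\lambda\int_\Sigma H\,d\sigma .
\]
\end{lem}
\begin{proof}
For $t\ge1$ we have $tA\in\mathcal A$, $r_0(tA)=tr$, and
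\[
\Per(tA)=t^{n-1}\int_\Sigma e^{-(t^2-1)|x|^2/2}\,d\sigma .
\]
By monotone convergence, the right derivative of $\Per(tA)$ at $t=1$ is $\int(n-1-|x|^2)\,d\sigma\in[-\infty,\infty)$. The derivative of $\gamma_n(tA)$ there is $\int_A(n-|x|^2)\,d\gamma_n$. Since $E(tA)\ge E(A)$, we get $\int|x|^2d\sigma<\infty$ and
\[
r|\sigma|+r\int_\Sigma(n-1-|x|^2)\,d\sigma-\lambda\int_A(n-|x|^2)\,d\gamma_n\ge0 .
\]
By a cutoff at infinity, we may now take $X=x$ in \eqref{first} and in the divergence theorem on $A$. The two integrals above become $\int H\,x\cdot N\,d\sigma$ and $\int x\cdot N\,d\sigma$. Using \eqref{compl}, we obtain
\[
0\le r|\sigma|+\int_\Sigma(rH-\lambda)\,x\cdot N\,d\sigma=r|\sigma|-\int_\Sigma(rH-\lambda)H\,d\sigma .\qedhere
\]
\end{proof}

The second deformation is by parallel sets. Let $\kappa_1,\dots,\kappa_{n-1}$ be the principal curvatures of $\Sigma$. They are defined almost everywhere, with $\sum\kappa_j=\dv_\Sigma N$. Put
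\[
q=\frac12\sum_{j=1}^{n-1}\min\{\kappa_j^2,1\}.
\]

\begin{lem}[\bf Parallel sets]\label{Lpar}
We have
\begin{gather}
r\int_\Sigma H\,d\sigma=-a^2|\sigma|,\label{p1}\\
(2-\lambda)\int_\Sigma H\,d\sigma+r\int_\Sigma(H^2-1-q)\,d\sigma+\frac{2a^2|\sigma|^2}{J_0}\ge0 .\label{p2}
\end{gather}
\end{lem}
\begin{proof}
Let $d$ be the signed distance to $\partial A$, negative in $A$. Put $A_t=\{d<t\}$, $V(t)=\gamma_n(A_t)$, and
\[
M(t)=\int_\Sigma\exp\Big(tH-\frac{t^2}2(1+q)\Big)\,d\sigma .
\]
Since $H$ and $q$ are bounded, $M$ is smooth, with
\[
M(0)=|\sigma|,\qquad M'(0)=\int H\,d\sigma,\qquad M''(0)=\int(H^2-1-q)\,d\sigma .
\]

By Lemma~\ref{reg}(2), each $z\notin\partial A$ equals $x+tN(x)$, where $t=d(z)$ and $x\in\Sigma$ is a nearest point. If $N$ is differentiable at $x$, the touching ball gives $1+t\kappa_j(x)\ge0$ for all $j$. The map $(x,t)\mapsto x+tN(x)$ is locally Lipschitz, so the remaining points $x$ contribute a null set. Its Jacobian from $d\sigma\,dt$ to $d\gamma_n$ at the relevant points is
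\[
e^{-t\,x\cdot N-t^2/2}\prod_j(1+t\kappa_j).
\]
For $\xi>-1$ we have $\xi-\log(1+\xi)\ge\frac14\min\{\xi^2,1\}$. So for $|t|\le1$ this Jacobian is at most the integrand of $M(t)$. As $\partial A$ is null, the area formula gives $V(t)-V(s)\le\int_s^tM$ for $-1\le s<t\le1$. Thus $V$ is Lipschitz on $[-1,1]$, and $V'\le M$ almost everywhere there.

For small $t$ of either sign, $V(t)>0$ and $A_t\subset T_t$, so $r_0(A_t)\le r+t$. By \eqref{coarea}, for almost every such $t$ we have $\Per(A_t)\le V'(t)$ and $A_t\in\mathcal A$. Minimality of $A$ now yields
\begin{equation}\label{sand}
G(t):=\frac{J(V(t))+E(A)}{r+t}\le V'(t)\le M(t)
\end{equation}
for almost every small $t$. By continuity, $G\le M$ on a neighborhood of $0$.

Both $G$ and $M$ are Lipschitz near $0$, and $G(0)=M(0)=|\sigma|$. Hence \eqref{sand} gives $V(t)=V(0)+|\sigma|t+O(t^2)$, and therefore
\[
G(t)=|\sigma|+\frac{(\lambda-1)|\sigma|}{r}\,t+O(t^2).
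\]
Since $G\le M$ on both sides of $0$, we get $M'(0)=(\lambda-1)|\sigma|/r$. This is \eqref{p1}.

Using \eqref{sand} again, we improve the expansion to
\[
V(t)=V(0)+|\sigma|t+\tfrac12M'(0)t^2+O(|t|^3).
\]
The function $(r+t)M(t)-J(V(t))-E(A)$ is nonnegative near $0$, and its constant and linear terms vanish. So its quadratic coefficient is nonnegative:
\[
2M'(0)+rM''(0)-\lambda M'(0)-J''(V(0))|\sigma|^2\ge0 .
\]
By \eqref{J}, this is \eqref{p2}.
\end{proof}

\subsection{Proof of the inequality}
\begin{thm}\label{key}
Every minimizer $A$ of $E$ satisfies
\begin{equation}\label{keyeq}
r\int_\Sigma q\,d\sigma\le\frac{2a^2|\sigma|}{rJ_0}\,E(A).
\end{equation}
Consequently $E\ge0$ on $\mathcal A$, and \eqref{main} holds.
\end{thm}
\begin{proof}
Insert Lemma~\ref{Ldil} in \eqref{p2}. The terms containing $\lambda$ cancel, and \eqref{p1} gives
\[
r\int_\Sigma q\,d\sigma\le2\int_\Sigma H\,d\sigma+\frac{2a^2|\sigma|^2}{J_0}
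=\frac{2a^2|\sigma|}{rJ_0}\big(r|\sigma|-J_0\big).
\]
This is \eqref{keyeq}. If $\inf E<0$, Lemma~\ref{exist} provides a minimizer with $E(A)<0$. That contradicts \eqref{keyeq}, since $q\ge0$ and $a>0$.
\end{proof}

\section{Uniqueness of the extremal set}\label{SecU}
Suppose that equality holds in \eqref{main}. Then $A\in\mathcal A$ and $E(A)\le0$. By Theorem~\ref{key}, $A$ is a minimizer with $E(A)=0$. We keep the notation of Section~\ref{SecV}, so now $J_0=r|\sigma|$, and we take the representative given by Lemma~\ref{reg}.

\begin{lem}\label{flat}
After a rotation, $A=A'\times\mathbb R^{n-1}$, where $A'$ is a finite union of bounded intervals with disjoint closures.
\end{lem}
\begin{proof}
Let $n\ge2$. By \eqref{keyeq}, $q=0$ almost everywhere, so the locally Lipschitz map $N$ is locally constant on $\Sigma$. Let $Z$ be the singular set. A component of $\Sigma$ is then an open subset of a hyperplane $\Pi$, and it is relatively closed in $\Pi\setminus Z$. Since $Z$ is closed and $\mathcal H^{n-2}(Z)=0$, the set $\Pi\setminus Z$ is connected and dense in $\Pi$. Hence $\Pi\subset\partial A$.

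Two nonparallel hyperplanes in $\partial A$ would meet in an $(n-2)$-dimensional set of singular points. So all these hyperplanes are parallel. They form a locally finite family, because the perimeter is finite. Thus $A=A'\times\mathbb R^{n-1}$, with $A'$ a locally finite union of intervals with disjoint closures. This is also true for $n=1$. Finally, $A'$ is bounded because $r<\infty$.
\end{proof}

\begin{proof}[Proof of the equality case in Theorem~\ref{T1}]
Let $x_1<\dots<x_{2k}$ be the endpoints of $A'$, so that $2r=x_{2k}-x_1$. An interval of length $2r$ has measure at most $\Psi(r)$, hence $a\le r$. Put $u_j=(-1)^jx_j$ and $b_j=\varphi(x_j)$, so that $|\sigma|=\sum b_j$. Move one endpoint $x_j$ outward with unit speed. The first two derivatives of the volume are $b_j$ and $-u_jb_j$. Those of the perimeter are $-u_jb_j$ and $(u_j^2-1)b_j$.

Suppose that $k\ge2$ and $j\in\{2,3\}$. This motion does not change $r$. The first-order condition is $\lambda=-ru_j$, and the second-order condition is
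\[
0\le r(u_j^2-1)b_j+\lambda u_jb_j+\frac{2a^2b_j^2}{J_0}=-rb_j+\frac{2a^2b_j^2}{r|\sigma|}.
\]
Thus $b_j\ge r^2|\sigma|/(2a^2)\ge|\sigma|/2$. Then $b_2+b_3\ge|\sigma|$, which is impossible since $b_1>0$.

So $A'=(s-r,s+r)$ for some $s$, with $u_1=r-s$ and $u_2=r+s$. Moving either endpoint now changes $r$ at rate $\frac12$. The first-order conditions read
\[
ru_j+\lambda=\frac{b_1+b_2}{2b_j},\qquad j=1,2 .
\]
Subtracting them and using $b_1/b_2=e^{2rs}$, we get $2rs=\sinh(2rs)$. Hence $s=0$.
\end{proof}

\section{The S-inequality for general convex sets}\label{SecS}
\subsection{Enlargements and dilations}
For $s>0$, let $A^s=\{x:\operatorname{dist}(x,A)<s\}$.

\begin{thm}\label{enl}
Let $A$ be a Borel set with $\gamma_n(A)>0$ and $r=r(A)<\infty$. Then, for $s>0$,
\[
\Psi^{-1}(\gamma_n(A^s))\ge\Big(1+\frac sr\Big)\Psi^{-1}(\gamma_n(A)).
\]
If equality holds, then for almost every $\tau\in(0,s)$ the set $A^\tau$ is an $o$-symmetric strip up to a null set.
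\end{thm}
\begin{proof}
The function $\alpha(\tau)=\Psi^{-1}(\gamma_n(A^\tau))$ is positive, finite and nondecreasing. By \eqref{coarea}, \eqref{rplus} and Theorem~\ref{T1}, for almost every $\tau$,
\[
2\varphi(\alpha)\alpha'\ge\Per(A^\tau)\ge\frac{2\alpha\varphi(\alpha)}{r(A^\tau)}\ge\frac{2\alpha\varphi(\alpha)}{r+\tau}.
\]
So $(\log\alpha)'\ge1/(r+\tau)$. The increment of a nondecreasing function is at least the integral of its derivative, and $\alpha(0+)\ge\Psi^{-1}(\gamma_n(A))$. This proves the inequality. If it is an equality, then equality holds throughout the last display for almost every $\tau<s$, and Theorem~\ref{T1} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Put $r=r(K)$ and $a=\Psi^{-1}(\gamma_n(K))$, so that $\gamma_n(tP)=\Psi(ta)$.

(1) Let $t>1$. The set $K-K$ contains $2\rho B$ for every $\rho<r$. If $r=\infty$, there is nothing to prove. Otherwise $K+\frac{t-1}2(K-K)$ contains $K^{(t-1)r}$, and we apply Theorem~\ref{enl}.

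(2) For $t>1$, convexity gives
\[
z+t(K-z)=K+(t-1)(K-z)\supset K^{(t-1)r},
\]
and Theorem~\ref{enl} applies again. In case of equality, some $K^\tau$ is an $o$-symmetric strip up to a null set. Comparing support functions shows that $K$ is such a strip too.

For $0<t<1$, apply this with the factor $1/t$ to $K'=z+t(K-z)$, which also has a largest ball centered at $z$. In case of equality $K'$ is an $o$-symmetric strip. Then $z$ lies on its middle hyperplane, so $K$ is an $o$-symmetric strip.

(3) If $z+\rho B\subset K$, then $(x-z)\cdot N\ge\rho$ on $\partial^*K$. The hypothesis and the divergence theorem give
\begin{equation}\label{cent}
\int_K(n-|x|^2)\,d\gamma_n=\int_K\big(n-x\cdot(x-z)\big)\,d\gamma_n
=\int_{\partial^*K}(x-z)\cdot N\,\varphi_n\,d\hm\ge\rho\Per(K).
\end{equation}
Let $\rho\uparrow r$. By Theorem~\ref{T1}, the left side is at least $J(\gamma_n(K))=\int_P(n-|x|^2)\,d\gamma_n$.
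\end{proof}

\subsection{Functional forms}
We pass to subgraphs, as is customary for the inequalities of Bobkov and Ehrhard \cite{La}. These sets are in general neither convex nor symmetric.

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $A_f=\{(x,y)\in\rn\times\mathbb R:\Phi(y)<f(x)\}$. Then $\gamma_{n+1}(A_f)=\int f\,d\gamma_n\in(0,1)$. Also $A_f\subset\{f>0\}\times\mathbb R$, so $r(A_f)\le r$.

For (1), we may assume that $|\nabla f|\in L^1(\gamma_n)$. Put $f_\varepsilon=\varepsilon+(1-2\varepsilon)f$. The set $A_{f_\varepsilon}$ is the subgraph of the locally Lipschitz function $\Phi^{-1}\circ f_\varepsilon$, so
\[
\Per(A_{f_\varepsilon})=\int\sqrt{I(f_\varepsilon)^2+|\nabla f_\varepsilon|^2}\,d\gamma_n .
\]
Lower semicontinuity and dominated convergence give $\Per(A_f)\le\int\sqrt{I(f)^2+|\nabla f|^2}\,d\gamma_n$. Now apply Theorem~\ref{T1} in $\mathbb R^{n+1}$.

In (2), the hypothesis implies $(A_f)^s\subset A_g$, and Theorem~\ref{enl} gives the claim.
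\end{proof}

\subsection{Two applications}
For centered Gaussian vectors the next statement is in \cite{LO}, where the deduction of the moment inequality is credited to Szarek. Theorem~\ref{T2} allows an arbitrary mean.

\begin{cor}
Let $X$ be a Gaussian vector, not necessarily centered, in a separable Banach space, and let $\xi$ be a standard normal variable. Then $s\mapsto s^{-1}\Psi^{-1}(\mathbb P(\|X\|\le s))$ is nondecreasing on $(0,\infty)$, and for $p>q>0$
\[
\frac{(\mathbb E\|X\|^p)^{1/p}}{(\mathbb E|\xi|^p)^{1/p}}\le\frac{(\mathbb E\|X\|^q)^{1/q}}{(\mathbb E|\xi|^q)^{1/q}} .
\]
\end{cor}
\begin{proof}
In distribution, $X$ is the almost sure limit of sums $X_n=x_0+\sum_{i\le n}\xi_ix_i$ with independent standard normal $\xi_i$. The sets $K(s)=\{y\in\rn:\|x_0+\sum y_ix_i\|\le s\}$ are closed and convex. For $t\ge1$ the triangle inequality gives
\[
K(s)+\tfrac{t-1}2\big(K(s)-K(s)\big)\subset K(ts).
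\]
By Theorem~\ref{T2}(1), $\mathbb P(\|X_n\|\le ts)\ge\Psi\big(t\Psi^{-1}(\mathbb P(\|X_n\|\le s))\big)$; the cases of probability $0$ or $1$ are trivial. In the limit,
\[
\mathbb P(\|X\|\le ts)\ge\Psi\big(t\Psi^{-1}(\mathbb P(\|X\|<s))\big).
\]
Taking right limits in $s$ proves the monotonicity.

Assume that $X$ is not identically zero, and choose $c>0$ with $\mathbb E|c\xi|^q=\mathbb E\|X\|^q$. The function $D(s)=\mathbb P(\|X\|>s)-\mathbb P(|c\xi|>s)$ satisfies $\int_0^\infty s^{q-1}D\,ds=0$. By the monotonicity, either $D=0$ almost everywhere, or there is $s_0\in(0,\infty)$ with $D\ge0$ on $(0,s_0)$ and $D\le0$ on $(s_0,\infty)$. In the second case
\[
\int_0^\infty s^{p-1}D\,ds=\int_0^\infty(s^{p-q}-s_0^{p-q})s^{q-1}D\,ds\le0 .
\]
In both cases $\mathbb E\|X\|^p\le\mathbb E|c\xi|^p$.
\end{proof}

Finally we return to the $L_p$-Gaussian surface area measure $dS_{p,\gamma_n,K}=h_K^{1-p}dS_{\gamma_n,K}$. The following bound is proved in \cite[Section 4]{Liu} for $o$-symmetric bodies of measure $\frac12$.

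\begin{cor}
Let $p\ge1$, and let $K$ be a convex body whose Gaussian barycenter is the origin, or which has a largest inscribed ball centered at the origin. If $\gamma_n(RB)=\gamma_n(K)$, then
\[
|S_{p,\gamma_n,K}|\ge R^{-p}J(\gamma_n(K)).
\]
\end{cor}
\begin{proof}
By \cite[Section 4]{Liu}, convex bodies $K,L$ of equal Gaussian measure that contain the origin in their interiors satisfy $\int h_L^p\,dS_{p,\gamma_n,K}\ge\int h_K^p\,dS_{p,\gamma_n,K}$. Taking $L=RB$ and using \eqref{dil}, we get
\[
R^p|S_{p,\gamma_n,K}|\ge\int_K(n-|x|^2)\,d\gamma_n .
\]
Under either hypothesis \eqref{cent} holds with $\rho=r(K)$, and Theorem~\ref{T1} finishes the proof.
\end{proof}

\end{document}
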